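\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\h}{\mathbb{H}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hr}{\mathbb{H}^2\times\mathbb{R}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Per}{\operatorname{Per}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Proper Minimal Surfaces of Every Conformal Type in $\hr$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every open Riemann surface admits a proper conformal minimal immersion in $\hr$, and even one whose projection to $\h$ is proper. Every compact Riemann surface, punctured at any nonempty finite set, admits a complete one of finite total curvature. Both results come with Runge approximation and prescribed flux.
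\end{abstract}

\maketitle

\section{Introduction}

Which Riemann surfaces occur as proper minimal surfaces in a given space? In $\R^3$ all open Riemann surfaces do, by a theorem of A.~Alarc\'on and F.~J.~L\'opez \cite{AL}. Its proof rests on the Weierstrass representation, which makes Runge's theorem available; see \cite{AFL}. In $\mathbb{H}^3$ the answer is different. Minimal surfaces there have curvature at most $-1$, so none is conformally $\C$.

In $\hr$, the bounded entire graphs of B.~Nelli and H.~Rosenberg \cite{NR} are conformally the disc. P.~Collin and H.~Rosenberg \cite{CR} found entire minimal graphs that are conformally $\C$, disproving a conjecture of Schoen and Yau. F.~Mart\'in and M.~M.~Rodr\'iguez \cite{MR} realized every planar topology by a parabolic properly embedded minimal surface, and B.~Coskunuzer \cite{Co} realized every orientable open topology. These constructions do not prescribe the complex structure.

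The same is true for finite total curvature. L.~Hauswirth and H.~Rosenberg \cite{HR} proved that a complete example is conformally a finitely punctured compact surface. There are examples of every genus with sufficiently many ends \cite{MMR}. To our knowledge, it was not known which punctured surfaces occur.

We show that there is no restriction in either case. Every open Riemann surface $M$ is a properly immersed minimal surface in $\hr$. The immersion can be chosen to project properly to $\h$, to have any vertical flux, and to approximate any given immersion of a Runge domain that does not lie in a vertical plane (Theorem \ref{main}). When $M$ is a finitely punctured compact surface, the same approximation is possible by complete immersions of finite total curvature (Theorem \ref{ftc}). It follows that a symmetric space of noncompact type contains proper minimal surfaces of every conformal type exactly when its rank is at least two. Our surfaces are immersed; we do not address the embedded problem.

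The induction, and the treatment of periods, follow the Euclidean scheme of \cite{AL,AFL}. The difficulty is that the data of a minimal surface in $\hr$ include a solution of a nonlinear equation, which in general blows up when it is continued to a larger domain. We add to the holomorphic data a term of high frequency. It is negligible inside the given domain, and it forces any solution on the larger domain to take nearly the old boundary values. Geometrically, this attaches a large number of almost vertical half-planes along the boundary. The idea of adding many vertical pieces at small cost on a compact set comes from \cite{CR}. That of attaching a family of planes by a high power of a coordinate comes from the Riemann--Hilbert method of \cite{ADFL}.

\section{Preliminaries}\label{prelim}

Let $M$ be a connected open Riemann surface. Holomorphic line bundles on $M$ are trivial, so we may fix a holomorphic $1$-form $\omega$ without zeros. We write $\Delta$ for the Laplacian of $|\omega|^2$, and $*dw=w_x\,dy-w_y\,dx$ in a conformal coordinate. The closed disc of radius $R$ about a point $o\in\h$ is $B_R$.

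\begin{definition}
A \emph{Runge domain} is a compact connected subsurface $K\subset M$ with real analytic boundary such that $M\setminus K$ has no relatively compact component. By a \emph{minimal immersion of $K$} we mean a conformal minimal immersion $X=(f,h)$ of a neighbourhood of $K$ in $\hr$. It is \emph{nonvertical} if its image lies in no vertical plane. Its \emph{flux} is the homomorphism $\gamma\mapsto\int_\gamma *dh$ on $H_1(K,\mathbb Z)$.
\end{definition}

We identify the positive orthonormal frames $(e_1,e_2)$ of $\h$ with $G=\mathrm{PSL}_2(\R)$. Let $Y_1=\frac12\operatorname{diag}(1,-1)$, $Y_2$ and $Y_3$ generate, by right multiplication, the parallel motion along $e_1$, the parallel motion along $e_2$, and the rotation of a frame. A frame field $g$ along a map $f$ satisfies
\[
g^{-1}dg=\Re\sigma\,Y_1+\Im\sigma\,Y_2+\eta\,Y_3,
\]
where $df=\Re\sigma\,e_1+\Im\sigma\,e_2$ and $\nabla e_1=\eta\,e_2$. The integrability conditions are
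\begin{equation}\label{structure}
d\sigma+i\eta\wedge\sigma=0,\qquad d\eta=\Re\sigma\wedge\Im\sigma .
\end{equation}

\begin{definition}
\emph{Data} on an open subset of $M$ consist of holomorphic functions $a,b$ without common zeros and a real solution $w$ of
\begin{equation}\label{pde}
\Delta w=F(w):=|a|^4e^{2w}-|b|^4e^{-2w}.
\end{equation}
To the data we associate the forms
\begin{equation}\label{forms}
\sigma=e^{w}a^2\omega+e^{-w}\,\overline{b^2\omega},\qquad \eta=*dw,\qquad dh=2\Im(ab\,\omega).
\end{equation}
\end{definition}

The next lemma is a version of the usual description by harmonic maps; compare \cite{Hi,HR}.

\begin{lemma}
Data on a connected open set determine a conformal minimal immersion $(f,h)$ of its universal cover, unique once $g$ and $h$ are given at one point. Every conformal minimal immersion of a connected open subset of $M$ arises from data, with $g$ single valued.
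\end{lemma}

\begin{proof}
Since $i\eta=\partial w-\bar\partial w$, each summand of $\sigma$ satisfies the first equation in \eqref{structure}. The second equation is \eqref{pde}. Hence $g$ exists, and $f$ is harmonic. Moreover
\[
|\sigma|^2+dh^2=\big(|a|^2e^{w}+|b|^2e^{-w}\big)^2|\omega|^2 ,
\]
so $(f,h)$ is a conformal harmonic immersion.

Conversely, the connection makes $f^*T\h$ a holomorphic line bundle. Take a holomorphic section without zeros and write it as $e^we_1$. Then $\eta=*dw$ and $\sigma=e^w\alpha\omega+e^{-w}\overline{\beta\omega}$. The functions $\alpha,\beta$ are holomorphic because $f$ is harmonic. Conformality gives $\alpha\beta\omega^2=(i\partial h)^2$, and $\alpha,\beta$ have no common zero. If $\alpha\not\equiv0$, its zeros therefore have even order. Multiplying the section by a holomorphic unit, we get $\alpha=a^2$, and we put $b=i\partial h/(a\omega)$. If $\alpha\equiv0$, we arrange $\beta=1$ and take $a=0$, $b=1$.
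\end{proof}

The tangent plane is vertical exactly where $|b|=e^w|a|$. We call such points \emph{vertical}. Where $ab\neq0$ we put
\[
u=w+\log|a/b|,\qquad dZ=dx+i\,dy=2ab\,\omega .
\]
We call $|dZ|^2$ the \emph{flat metric}. The \emph{natural frame} is obtained by rotating $g$ through the angle $\arg(a/b)$. In this frame
\begin{equation}\label{natural}
\sigma=\cosh u\,dx+i\sinh u\,dy,\qquad\eta=*du,\qquad u_{xx}+u_{yy}=\sinh u\cosh u ,
\end{equation}
and the induced metric is $\cosh^2u\,|dZ|^2$. If $u\equiv0$, then $f$ maps into a geodesic. So the vertical points of a nonvertical immersion form a proper real analytic subset.

\begin{remark}\label{gauge}
If $\omega=\kappa\,dz$ on an open set, we may replace $\omega$ by $dz$ there. The data become $(a,\kappa b,w+\log|\kappa|)$ and $g$ is rotated through $\arg\kappa$. The function $a$, the form $b\omega$, and all the objects in \eqref{natural} are unchanged.
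\end{remark}

The function $F$ is nondecreasing in $w$; in fact
\begin{equation}\label{mono}
F'(w)\geq4|ab|^2 .
\end{equation}
On a compact domain with smooth boundary, fix $\beta\ge0$ with $\Delta\beta=-1$. For any right hand side that is nondecreasing in $w$, the functions $\pm A(1+\beta)$ are barriers when $A$ is large. Thus the Dirichlet problem with smooth boundary values has a unique solution. By the maximum principle and elliptic estimates, it depends continuously in $C^1$ on $(a,b)$ in $C^0$ and on the boundary values in $C^2$.

We will use the following classical results.

\begin{theorem}\label{classical}
Let $C$ be a compact subset of an open Riemann surface $\Omega$, such that $\Omega\setminus C$ has no relatively compact component.
\begin{enumerate}
\item[(i)] \textup{(Bishop \cite{Bi})} A continuous function on $C$ that is holomorphic in $\Int C$ is a uniform limit of holomorphic functions on $\Omega$.
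\item[(ii)] \textup{(Behnke--Stein, Royden \cite{Ro})} If $\Omega$ is a finitely punctured compact surface, then holomorphic functions and $1$-forms near $C$ are uniform limits on $C$ of meromorphic ones with poles only at the punctures.
\item[(iii)] \textup{(Lax, Malgrange \cite{Ma})} If $q$ is real analytic on $\Omega$, a solution of $\Delta v=qv$ near $C$ is a limit on $C$, with its first derivatives, of solutions on $\Omega$.
\end{enumerate}
\end{theorem}

The paper proceeds as follows. Section \ref{example} describes a vertical half-plane that is bent near its edge. In Section \ref{periods} we build the deformations that close periods. Section \ref{extension} extends an immersion across annuli and along arcs, keeping the new part away from a given vertical cylinder. In Section \ref{final} we prove the theorems.

\section{An Example}\label{example}

Fix $\Lambda>0$ and let $U:[0,\infty)\to(0,\Lambda]$ solve $U'=-\sinh U$, $U(0)=\Lambda$. Then $u=U(-y)$ solves \eqref{natural} on $\{y\le0\}$, and the natural frame is
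\[
g(x,y)=g_0\exp(xY_1)\exp\big(U(-y)Y_2\big).
\]
As $y\to-\infty$ the surface approaches the vertical plane over the geodesic tangent to the first vector of $g_0$. It bends towards the second vector, and its edge projects to the curve at distance $\Lambda$ from that geodesic.

We need two lemmas to recognize this example in a limit. The decay estimate in the first is well known; see \cite{HTTW}.

\begin{lemma}\label{decay}
Let $u$ solve $u_{xx}+u_{yy}=\sinh u\cosh u$.
\begin{enumerate}
\item[(i)] At the centre of a disc of radius $r\ge2$ on which $u$ is defined, $|u|+|\nabla u|\le Ce^{-r/2}$, with $C$ absolute.
\item[(ii)] If $u$ is bounded on $\{y\le0\}$ and equals $\pm\Lambda$ on $\{y=0\}$, then $u=\pm U(-y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\log\big(8/(1-|Z|^2)\big)$ is a supersolution on the unit disc. Hence $|u|\le\log8$ on the disc of radius $r-1$. The absolute value of the difference of two solutions is a subsolution of $v_{xx}+v_{yy}=v$. Comparing $|u|$ with a multiple of $\cosh(x/\sqrt2)\cosh(y/\sqrt2)$, and using the interior gradient estimate, gives (i). The same comparison for $|u\mp U(-y)|$ on large half-discs gives (ii).
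\end{proof}

\begin{lemma}\label{ode}
Let $g:[0,\ell]\to \mathrm{SL}_2(\R)$ satisfy $g^{-1}g'=\lambda Y_1+P$, with $\lambda$ constant, and put $x=\lambda\ell$. Then
\[
\big\|g(0)^{-1}g(\ell)-\exp(xY_1)\big\|\le e^{|x|/2}\Big(\exp\int_0^\ell\|P\|-1\Big).
\]
\end{lemma}

\begin{proof}
Iterate the variation of constants formula, using $\|\exp(r\lambda Y_1)\|=e^{r|\lambda|/2}$ for $r\geq0$. The term of order $j$ in $P$ has norm at most $e^{|x|/2}(\int\|P\|)^j/j!$.
\end{proof}

\section{Periods}\label{periods}

Let $X$ be a nonvertical minimal immersion of a Runge domain $K$, with data $(a,b,w)$. Choose a point $p_0\in\Int K$ that is not vertical. Choose piecewise smooth Jordan curves $\gamma_1,\dots,\gamma_n\subset\Int K$, meeting only at $p_0$, whose union $C$ is a deformation retract of $K$. For any data near $C$, let
\[
\Per\in(G\times\C)^n
\]
consist of the holonomies of $g^{-1}dg$ and the integrals of $2ab\,\omega$ along the $\gamma_j$. It depends smoothly on the restrictions of $a,b,w,dw$ to $C$, in the uniform norm. Data on a domain that deformation retracts to $C$, with the same periods as $X$, define a single valued immersion with the same flux as $X$. We always give $g$ and $h$ their original values at $p_0$.

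\begin{lemma}\label{spray}
There is a smooth family of data $(a_s,b_s,w_s)$ near $K$, for $s$ near $0\in\R^{5n}$, equal to $(a,b,w)$ at $s=0$, such that $s\mapsto\Per$ is a local diffeomorphism at $0$. The functions $a_s-a$ and $b_s-b$ are linear in $s$ and holomorphic on $M$.
\end{lemma}

\begin{proof}
First consider continuous variations $(\dot a,\dot b)$ on $C$, with $w$ fixed. Let $T$ be tangent to $\gamma_j$ at a point that is not vertical. The real linear map
\[
(\dot a,\dot b)\mapsto\big(\dot\sigma(T),\ \dot ab+a\dot b\big)
\]
is an automorphism of $\C^2$. This is clear if $ab=0$. Otherwise an element of the kernel has the form $(\lambda a,-\lambda b)$, and $\dot\sigma(T)=0$ gives $|\lambda|e^w|a|^2=|\lambda|e^{-w}|b|^2$, so $\lambda=0$.

Take a short arc of $\gamma_j\setminus\{p_0\}$ without vertical points. Variations supported there change $\int ab\,\omega$ and $\sigma$ independently, and do not affect the other curves. The variation of the holonomy is conjugate to
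\[
\int\operatorname{Ad}_g(\Re\dot\sigma\,Y_1+\Im\dot\sigma\,Y_2).
\]
The plane $\operatorname{Ad}_g\operatorname{span}(Y_1,Y_2)$ consists of the infinitesimal translations through the point $f$. The map $f$ is not constant on the arc, and two different such planes span $\mathfrak{sl}_2(\R)$. So there are $5n$ variations whose images under $d\Per$ form a basis. By Theorem \ref{classical}(i) we may take them holomorphic on $M$.

Next we complete each of them to a solution of the linearized equation
\[
\Delta\dot w-F'(w)\dot w=\dot F,
\]
where $\dot F$ is the variation of $F$ due to $(\dot a,\dot b)$. We can do so with $\dot w$ and $d\dot w$ arbitrarily small on $C$. Indeed, let $0\le\chi\le1$ equal $1$ near $C$ and have support of small area. On a slight enlargement of $K$, solve the equation with right hand sides $\chi\dot F$ and $(1-\chi)\dot F$ and zero boundary values. The first solution is small in $W^{2,4}$, hence in $C^1$. The second solves the homogeneous equation near $C$. By Theorem \ref{classical}(iii), it becomes small on $C$ after we subtract a homogeneous solution defined near $K$.

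We now have variations $(\dot a_i,\dot b_i,\dot w_i)$ whose images under $d\Per$ still form a basis. Put $a_s=a+\sum s_i\dot a_i$ and $b_s=b+\sum s_i\dot b_i$. Let $w_s$ solve \eqref{pde} on a smaller enlargement of $K$, with boundary values $w+\sum s_i\dot w_i$. By the implicit function theorem $w_s$ is smooth in $s$, and its derivatives at $0$ are the $\dot w_i$.
\end{proof}

\begin{remark}\label{degree}
Let $S\subset\R^{5n}$ be a small closed ball about $0$. By degree theory, any continuous map on $S$ that is uniformly close enough to $s\mapsto\Per(a_s,b_s,w_s)$ takes the value $\Per(a,b,w)$.
\end{remark}

\section{Extension of an Immersion}\label{extension}

\begin{proposition}\label{annuli}
Let $K\subset\Int L$ be Runge domains such that $L$ is obtained by attaching an annulus to each component of $\partial K$. Let $X=(f,h)$ be a nonvertical minimal immersion of $K$ with $f(\partial K)\cap B_R=\emptyset$, and let $R'>0$. Then $X$ can be approximated in $C^1(K)$ by conformal minimal immersions $(\tilde f,\tilde h)$ of $\Int L$, continuous on $L$, with the same flux as $X$ and with
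\[
\tilde f(L\setminus\Int K)\cap B_R=\emptyset,\qquad \tilde f(\partial L)\cap B_{R'}=\emptyset .
\]
\end{proposition}

\begin{proof}
Each annulus has a conformal coordinate $z=t+i\theta$ with $0\le t\le T$ and $\theta\in\R/2\pi\mathbb Z$, where $t=0$ on $\partial K$. It extends slightly across both boundary curves. We work on all the annuli at once and do not distinguish them in the notation. On each of them we take $\omega=dz$, as in Remark \ref{gauge}.

Enlarge $K$ by a thin collar whose image under $f$ misses $B_R$, so that $\partial K$ contains only finitely many vertical points. We keep the notation $K$ and $z$. It is now enough to approximate in $C^1$ on compact subsets of $\Int K$, and to keep the image of the collar off $B_R$.

\medskip
\noindent\emph{The half-planes.} A frame $(e_1,e_2)$ determines a closed half-plane of $\h$: its boundary is tangent to $e_1$, and $e_2$ points into it. Call the frame \emph{exterior} if this half-plane misses $B_R$. This is an open condition.

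Along $\partial K$, let $\varphi\in\R/2\pi\mathbb Z$ be the angle through which $g$ must be rotated so that $e_2$ points radially away from $o$. The rotated frames are exterior. Put
\[
c=e^{w-i\varphi}\quad\text{on }\partial K .
\]
The equality $b=ca$ can hold only at vertical points, where $a\neq0$. Adding a small constant to $\varphi$, we get $b\neq ca$ on $\partial K$, and the rotated frames are still exterior.

Take the family of Lemma \ref{spray} on a small ball $S$. Approximate $a_s,b_s$ on $K$ by holomorphic functions $\hat a,\hat b$ on $M$. Approximate $e^{w_s-i\varphi}$ in $C^2(\partial K)$ by a function
\[
\hat c=e^{jz}\exp(\text{a Laurent polynomial in }e^z),\qquad j\in\mathbb Z,
\]
using the Fej\'er means of the periodic part of its logarithm. Let $\hat w$ solve \eqref{pde} on $K$ for $(\hat a,\hat b)$, with $\hat w=\log|\hat c|$ on $\partial K$. All these functions depend continuously on $s\in S$.

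Let $\epsilon>0$ be small. Choosing first $S$ and then the approximations, we arrange that:
\begin{itemize}
\item $\hat a,\hat b,\hat w,d\hat w$ are $\epsilon$-close to $a,b,w,dw$ on $K$, and $\hat c$ is $\epsilon$-close to $c$ on $\partial K$;
\item Remark \ref{degree} applies to every continuous map close enough to $s\mapsto\Per(\hat a,\hat b,\hat w)$.
\end{itemize}
Fix a small $\delta>0$ such that $\hat b\ne\hat c\hat a$ for $|t|\le\delta$. From now on, constants do not depend on $s$ or on the large integer $N$, and limits as $N\to\infty$ are uniform in $s$.

\medskip
\noindent\emph{The new holomorphic data.} Put
\[
E=\sqrt N\,e^{Nz},\qquad\rho=e^{2Nt},\qquad\rho_T=e^{2NT},
\]
so that $|E|^2=N\rho$. Let $\chi(t)\in[0,1]$ be a cutoff equal to $1$ for $t\ge-\delta/2$ and to $0$ for $t\le-\delta$, extended by zero to $K$. The form $E\bar\partial\chi$ is exponentially small. On a compact neighbourhood of $L$, the operator $\bar\partial$ has a linear right inverse that is bounded in the uniform norm. So there are holomorphic functions near $L$, continuous in $s$, with
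\begin{equation}\label{new}
a_N=\hat a+\chi E+O(e^{-\delta N/4}),\qquad b_N=\hat b+\chi E\hat c+O(e^{-\delta N/4}).
\end{equation}
For large $N$ they have no common zero in $L$. For $t\ge\delta$ the term $E$ dominates. For $|t|\le\delta$ we have $b_N-\hat ca_N\to\hat b-\hat c\hat a\neq0$. On the rest of $K$ they converge to $\hat a,\hat b$.

Let $F_N$ be the right hand side of \eqref{pde} for $(a_N,b_N)$. Define $W_N$ to be $\hat w$ on $K\setminus\{t>-1/N\}$ and $\log|\hat c|$ on $\{t\ge0\}$, and interpolate with a fixed cutoff function of $Nt$. Since $\hat w-\log|\hat c|=O(|t|)$, we have $\Delta W_N=O(N)$ on the band $-1/N\le t\le0$.

\begin{claim}\label{sup}
Fix $\Lambda>0$. Let $w_N$ solve $\Delta w_N=F_N(w_N)$ on $L$, and suppose that $u_N=w_N+\log|a_N/b_N|$ satisfies $|u_N|\le\Lambda$ on $\partial L$. Then, for constants $C,k>0$,
\begin{align}
|w_N-W_N|&\le CN^{-1/2}&&\text{on }K\cup\{t\le T/2\},\label{inner}\\
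|u_N|&\le CN^{-1/2}e^{-k\rho}+\Lambda e^{-k(\rho_T-\rho)}&&\text{on }\{0\le t\le T\}.\label{outer}
\end{align}
\end{claim}

\begin{proof}[Proof of Claim \ref{sup}]
Let $e_N=\Delta W_N-F_N(W_N)$. In $F_N(W_N)$, the terms of degree one, two and three in $E$ are $O(|E|+|E|^3)$. Where $\chi=1$, the term of degree four is
\[
|E|^4\big(e^{2W_N}-|\hat c|^4e^{-2W_N}\big).
\]
It vanishes for $t\ge0$, and for $t\le0$ it is $O(N^2\rho^2|t|)=O(N\rho^{1/2})$. The terms without $E$ cancel $\Delta W_N$ off $\{t>-1/N\}$, and $W_N$ is harmonic for $t\geq0$. Hence
\begin{equation}\label{error}
|e_N|\le C_0N^{3/2}\chi\,(\rho^{1/2}+\rho^{3/2})+O(e^{-\delta N/4}).
\end{equation}

The difference $v=w_N-W_N$ satisfies $\Delta v-qv=-e_N$, where $q\ge0$ is a mean value of $F_N'$. For $t\ge0$ we have $|a_Nb_N|\ge mN\rho$ with $m>0$ fixed, so $q\ge4m^2N^2\rho^2$ there, by \eqref{mono}.

Choose a smooth $\Psi:\R\to[-2,0]$ that equals $-e^\tau$ for $\tau\le0$ and is constant for $\tau\ge1$. With $\beta\geq0$ and $\Delta\beta=-1$ on $L$, put
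\[
V=N^{-1/2}\Big(\beta+2C_0\big(A+\chi\,\Psi(Nt)\big)\Big),\qquad A>2 .
\]
We check that $\Delta V-qV\le-|e_N|$. The term with $\beta$ absorbs all exponentially small errors. For $t\le0$, the Laplacian of the other term is $-2C_0N^{3/2}\chi\rho^{1/2}$, up to such an error. For $t\ge0$, that term contributes at most
\[
2C_0N^{3/2}\big(\sup|\Psi''|-4m^2(A-2)\rho^2\big)\le-2C_0N^{3/2}\rho^2
\]
if $A$ is a large constant. This proves the inequality. By the maximum principle, for $D=L$ and for $D=K\cup\{t\le T/2\}$,
\begin{equation}\label{mp}
\sup_D|v|\le CN^{-1/2}+\sup_{\partial D}|v| .
\end{equation}

For $t\ge0$ we have $u_N=v+O(N^{-1/2})$ and $\Delta|u_N|\ge4m^2N^2\rho^2|u_N|$. On functions of $\rho$, the Laplacian is $4N^2\rho^2(\partial_\rho^2+\rho^{-1}\partial_\rho)$. So $e^{\pm k\rho}$ are supersolutions when $k^2+k\le m^2$, and
\begin{equation}\label{mp2}
|u_N|\le e^{-k(\rho-1)}\max_{t=0}|u_N|+\Lambda e^{-k(\rho_T-\rho)} .
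\end{equation}
By \eqref{mp} with $D=L$, the maximum here is bounded. Hence $v=O(N^{-1/2})$ on $\{t=T/2\}$. Now \eqref{mp} gives \eqref{inner}, and then \eqref{mp2} gives \eqref{outer}.
\end{proof}

Let $t_N=-(\log N)/(8N)$. On the circle $t=t_N$ we have $\rho=N^{-1/4}$ and $|E|=N^{3/8}$. There $E$ already dominates the data, but it has not yet moved the surface.

\begin{claim}\label{inside}
Under the same hypotheses, $w_N\to\hat w$ in $C^1$ on compact subsets of $\Int K$. Moreover the forms \eqref{forms} of the two sets of data satisfy, uniformly in $\theta$,
\[
\int_{-\delta/2}^{t_N}\big(|\sigma_N-\hat\sigma|+|\eta_N-\hat\eta|\big)\,dt\longrightarrow0 .
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{inside}]
The first statement follows from \eqref{inner} and interior estimates. For $-\delta\le t\le0$ we have $q\le C(1+N^2\rho^2)$. So \eqref{inner} and \eqref{error} give
\[
|\Delta v|\le C\big(N^{-1/2}+N^{3/2}e^{Nt}\big).
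\]
At a point with $-\delta/2\le t\le t_N$, the gradient estimate on the disc of radius $|t|/2$ yields $|dv|\le CN^{-1/2}/|t|$. Here $W_N=\hat w$, so the integral of $|\eta_N-\hat\eta|$ is $O(N^{-1/2}\log N)$. Also $|\sigma_N-\hat\sigma|\le C(N^{-1/2}+|E|+|E|^2)$, whose integral is $O(N^{-1/4})$.
\end{proof}

\noindent\emph{The new immersion.} Put $\zeta=\hat c\,e^{2Nz}$ and fix $\Lambda>R'$. Let $w_N$ be the solution on $L$ with boundary values determined by
\begin{equation}\label{bc}
u_N=\Lambda\sin(\arg\zeta)\quad\text{on }\partial L .
\end{equation}
It is continuous in $s$. By Claim \ref{inside} and Remark \ref{degree}, for every large $N$ there is an $s\in S$ for which $(a_N,b_N,w_N)$ has the periods of $X$. Fix this $s$, and let $X_N=(f_N,h_N)$ be the resulting immersion of $L$.

Each point of $K\setminus\{t>t_N\}$ is reached from $p_0$ by a path of bounded length in $K\setminus\{t>-\delta/2\}$, followed if necessary by a segment on which $\theta$ is constant. By Claim \ref{inside} and Gronwall's inequality, the frames of $X_N$ and $X$ differ on this set by $O(\epsilon)+o(1)$. The constant in $O(\epsilon)$ depends only on $X$ and $K$.

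For small $\epsilon$ and large $N$, this has three consequences. It gives the required approximation. It keeps the image of the part of the collar where $t\le t_N$ off $B_R$. Finally, since $a_N/b_N=\hat c^{-1}(1+o(1))$ on $t=t_N$, the natural frames of $X_N$ along that circle lie in a fixed compact set of exterior frames.

It remains to locate the points with $t\ge t_N$.

\begin{claim}\label{limit}
Let $p_N\in\{t_N\le t\le T\}$, and suppose that $f_N(p_N)$ converges in $\h$ along a subsequence. Then the limit lies in the half-plane of an exterior frame. If $p_N\in\partial L$, the limit is at distance $\Lambda$ from the boundary of that half-plane.
\end{claim}

\begin{proof}[Proof of Claim \ref{limit}]
For $\frac12N^{-1/4}\le\rho\le1$, \eqref{new} and \eqref{inner} give $|u_N|\le CN^{-3/8}$. For $\rho\ge\frac12N^{-1/4}$, the flat metric is comparable to $|d(e^{2Nz})|^2$. Apply gradient estimates in the coordinate $e^{2Nz}$, on discs of radius $\frac12\min(\rho,1)$ and up to $\partial L$. With \eqref{outer} we get, in the flat metric and for $t\geq t_N$,
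\begin{equation}\label{grad}
|u_N|+|\nabla u_N|\le C\big(N^{-1/8}e^{-k\rho}+e^{-k(\rho_T-\rho)}\big).
\end{equation}

Next we join $p_N$ to the circle $t=t_N$ by a flat segment. By \eqref{new},
\[
dZ=2a_Nb_N\,dz=\big(1+O(N^{-3/8})\big)\,d\zeta,\qquad d\log\zeta=\big(2N+O(1)\big)\,dz .
\]
In the universal cover of the annulus, consider the sector $|\arg\zeta-\arg\zeta(p_N)|\le1$, $t_N\le t\le T$. Normalize $Z$ to equal $\zeta$ at a point of its inner edge. Integration gives $Z=(1+O(N^{-3/8}))\zeta$ on the sector. So the curve through $p_N$ on which $\arg Z$ is constant, say equal to $\alpha_N$, stays in the sector. It crosses the circles $t=\mathrm{const}$ almost orthogonally, and meets $t=t_N$ at a point $q_N$. Its flat arc length $r=|Z|$ satisfies $C^{-1}d\rho\le dr\le C\,d\rho$.

By \eqref{natural}, the natural frame $g_N$ along the segment from $q_N$ to $p_N$ satisfies $g_N^{-1}g_N'=\cos\alpha_N\,Y_1+P$, where
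\[
P=\cos\alpha_N(\cosh u_N-1)\,Y_1+\sin\alpha_N\sinh u_N\,Y_2+(*du_N)(\partial_r)\,Y_3 .
\]
If we omit a final piece of length $\ell$, then by \eqref{grad}
\begin{equation}\label{small}
\int\|P\|\,dr\le C\big(N^{-1/8}+e^{-\ell/C}\big).
\end{equation}
Let $x_N$ be $\cos\alpha_N$ times the length of the segment. Passing to a subsequence, $g_N(q_N)$ converges to an exterior frame $g_0$, and one of three cases occurs.

\emph{Case 1. $|x_N|\to\infty$.} Fix a large $\ell$. By \eqref{small} and Lemma \ref{ode}, the frame at the beginning of the final piece diverges in $G$. The final piece changes it by a bounded factor. So $f_N(p_N)$ diverges, contrary to the hypothesis.

\emph{Case 2. $x_N\to x$, and $\rho_T-\rho(p_N)\to\infty$.} By \eqref{grad}, the integral of $\|P\|$ over the whole segment tends to zero. So $g_N(p_N)\to g_0\exp(xY_1)$, and the limit lies on the boundary of the half-plane of $g_0$.

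\emph{Case 3. $x_N\to x$, and the flat distance from $p_N$ to $\partial L$ tends to $d<\infty$.} The segments have length tending to infinity. Hence $\cos\alpha_N\to0$, and we may assume $\sin\alpha_N\to\pm1$. Seen from $p_N$, the flat annuli converge to a half-plane, and the segments converge to a ray perpendicular to its edge. The boundary values \eqref{bc} converge to $\pm\Lambda$, with the same sign.

By elliptic estimates and Lemma \ref{decay}(ii), $u_N$ converges locally in $C^1$, up to the boundary, to $\pm U$ of the distance to the edge. So $P\to\sinh U\,Y_2$ on the final piece, whichever sign occurs. That piece therefore multiplies the frame, in the limit, by
\[
\exp\Big(\int_d^{d+\ell}\sinh U\ Y_2\Big)=\exp\big((U(d)-U(d+\ell))Y_2\big).
\]
Use Lemma \ref{ode} and \eqref{small} on the rest of the segment, and let $\ell\to\infty$. We obtain
\[
g_N(p_N)\to g_0\exp(xY_1)\exp(U(d)Y_2).
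\]
This is a frame of the example in Section \ref{example}. Its base point lies in the half-plane of $g_0$, at distance $U(d)$ from the boundary. If $p_N\in\partial L$, we are in this case with $d=0$.
\end{proof}

The half-plane of an exterior frame misses $B_R$. A point of it at distance $\Lambda$ from its boundary is at distance at least $\Lambda>R'$ from $o$. The discs $B_R$ and $B_{R'}$ are compact. So for large $N$, Claim \ref{limit} shows that $f_N(\{t\ge t_N\})$ misses $B_R$ and that $f_N(\partial L)$ misses $B_{R'}$. This proves Proposition \ref{annuli}.
\end{proof}

The topology is changed by adding arcs.

\begin{proposition}\label{arc}
Let $X=(f,h)$ be a nonvertical minimal immersion of a Runge domain $K$, with $f(\partial K)\cap B_R=\emptyset$. Let $J$ be a smooth embedded arc that meets $K$ exactly at its two endpoints, transversally. Assume that $M\setminus(K\cup J)$ has no relatively compact component. Then $X$ can be approximated in $C^1(K)$ by conformal minimal immersions $(\tilde f,\tilde h)$ of neighbourhoods of $K\cup J$ with $\tilde f(\partial K\cup J)\cap B_R=\emptyset$. Their flux can be any prescribed extension of the flux of $X$.
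\end{proposition}

\begin{proof}
Let $\gamma_{n+1}\subset K\cup J$ be a loop at $p_0$ that runs once along $J$. Extend $X$ along $J$ to a regular curve in $(\h\setminus B_R)\times\R$, and extend $g$ to a frame field along it, without changing them near $K$. Extend $w$ smoothly to $M$, choosing its normal derivative along $J$ so that $\eta=*dw$ on $J$.

To extend $a$ and $b$, let $T$ be the tangent vector of $J$ and choose a branch of $\sqrt{\omega(T)}$. Write
\[
A=e^{w/2}a\sqrt{\omega(T)},\quad B=e^{-w/2}b\sqrt{\omega(T)},\quad\lambda=A+i\bar B,\quad\mu=A-i\bar B .
\]
Then \eqref{forms} requires
\[
\sigma(T)=\lambda\mu,\qquad 2\,dh(T)=|\lambda|^2-|\mu|^2 .
\]
This is the Hopf map. The velocity of the curve determines $(\lambda,\mu)\neq(0,0)$ up to $(e^{i\vartheta}\lambda,e^{-i\vartheta}\mu)$. Furthermore
\[
\lambda\bar\mu=|A|^2-|B|^2+2i\Re(AB).
\]
So by the choice of $\vartheta$, the flux density $-2\Re(AB)$ takes any value between $-|\sigma(T)|$ and $|\sigma(T)|$. If $f(J)$ is long enough, we can choose $\vartheta$ continuously so that $(a,b)$ agrees with the given data near the endpoints, the flux along $\gamma_{n+1}$ has the prescribed value, and $|A|\ne|B|$ on some interior subarc.

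Take the family of Lemma \ref{spray}, extending $w_s-w$ to $M$ by a cutoff. Add five parameters that vary $(a,b)$ linearly on that subarc, as in the first part of its proof. The periods along $\gamma_1,\dots,\gamma_{n+1}$ then have a block triangular, invertible differential. So Remark \ref{degree} applies to this larger family.

By Theorem \ref{classical}(i), approximate $a_s,b_s$ on $K\cup J$ by holomorphic functions on $M$ that are affine in $s$. Let $\tilde F$ be the corresponding right hand side of \eqref{pde}. Then choose a cutoff $0\le\chi\le1$ equal to $1$ near $K\cup J$ and supported in a very thin neighbourhood of it. On a fixed compact domain containing $K\cup J$ in its interior, solve
\[
\Delta v=\chi\big(\tilde F(w_s+v)-\Delta w_s\big)
\]
with zero boundary values. At $v=0$ the right hand side is small on $K$. Off $K$ it is bounded and supported in a set of small area. So it is small in $L^4$. By monotonicity and the maximum principle $v$ is uniformly small. It is then small in $W^{2,4}$, and hence in $C^1$.

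With $w_s+v$ we obtain data near $K\cup J$ that are continuous in $s$ and as close as we like to $(a_s,b_s,w_s)$ on $K\cup J$. Remark \ref{degree} gives a parameter with the required periods. The corresponding immersion is close to $X$ on $K$ and to the chosen curve on $J$.
\end{proof}

\section{Main Theorems}\label{final}

\begin{theorem}\label{main}
Every open Riemann surface $M$ admits a conformal minimal immersion $(f,h):M\to\hr$ such that $f:M\to\h$ is proper.

More precisely, let $X_0$ be a nonvertical minimal immersion of a Runge domain $K_0\subset M$. Let $\mathfrak f:H_1(M,\mathbb Z)\to\R$ be a homomorphism extending its flux. Then $X_0$ can be approximated in $C^1(K_0)$ by such immersions of $M$ with flux $\mathfrak f$.
\end{theorem}

\begin{proof}
The first statement follows from the second: take for $K_0$ a disc, mapped conformally into $\h\times\{0\}$.

Write $X_0=(f_0,h_0)$, and choose $o$ and $R>0$ with $f_0(\partial K_0)\cap B_R=\emptyset$. Exhaust $M$ by Runge domains $K_j\subset\Int K_{j+1}$ such that $K_{j+1}$ is a regular neighbourhood either of $K_j$, or of $K_j\cup J$ with $J$ as in Proposition \ref{arc}. Such an exhaustion comes from a handle decomposition; see \cite{AFL}. We construct nonvertical minimal immersions $X_j=(f_j,h_j)$ of $K_j$, with flux given by $\mathfrak f$, such that for $j\geq1$:
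\begin{enumerate}
\item[(i)] $X_j$ is $\epsilon_j$-close to $X_{j-1}$ in $C^1(K_{j-1})$;
\item[(ii)] $f_j(K_j\setminus\Int K_{j-1})\cap B_{R+j-1}=\emptyset$;
\item[(iii)] $f_j(\partial K_j)\cap B_{R+j}=\emptyset$.
\end{enumerate}

Suppose $X_{j-1}$ is given. If an arc $J$ has to be added, apply Proposition \ref{arc} and restrict the result to a thin regular neighbourhood of $K_{j-1}\cup J$. We choose this neighbourhood with analytic boundary, and so thin that the projection of its part outside $\Int K_{j-1}$ misses $B_{R+j-1}$. In either case $K_j$ is now obtained by attaching annuli, and Proposition \ref{annuli} gives (i)--(iii). Finally we shrink $K_j$ slightly, so that $X_j$ is defined near it. This preserves (iii) and the properties of the exhaustion.

Each $\epsilon_j$ is chosen after $X_{j-1}$. If these numbers decrease fast enough, $X_j$ converges in $C^1$ on compact sets to an immersion $(f,h)$ that is as close as we like to $X_0$. The limit is conformal and harmonic, hence minimal, and its flux is $\mathfrak f$. By (i) and (ii),
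\[
\operatorname{dist}(f,o)\ge R+j-1-\sum_i\epsilon_i\quad\text{on }K_j\setminus K_{j-1}.
\]
So $f$ is proper.
\end{proof}

\begin{remark}
Start from a horizontal disc centred at $o$. Then $o$ has exactly one preimage under $f$, and it is a regular point. So the projection can be chosen of degree one, and in particular onto $\h$.
\end{remark}

\begin{corollary}
Let $Y$ be a symmetric space of noncompact type. Every open Riemann surface admits a proper conformal minimal immersion in $Y$ if and only if $Y$ has rank at least two.
\end{corollary}

\begin{proof}
Suppose the rank is at least two. A restricted root determines a subalgebra $\mathfrak{sl}_2(\R)$, which commutes with any vector in the kernel of that root. This gives a closed totally geodesic submanifold homothetic to $\hr$, and Theorem \ref{main} applies. In rank one, the Gauss equation bounds the curvature of a minimal surface above by a negative constant. The Ahlfors--Schwarz lemma then excludes $\C$.
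\end{proof}

\begin{theorem}\label{ftc}
Let $M=\overline M\setminus Q$, where $\overline M$ is a compact Riemann surface and $Q$ is finite and nonempty. Then $M$ admits a complete conformal minimal immersion in $\hr$ of finite total curvature. For $X_0$, $K_0$ and $\mathfrak f$ as in Theorem \ref{main}, it can be chosen with flux $\mathfrak f$ and arbitrarily close to $X_0$ in $C^1(K_0)$.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, we may assume that $X_0$ is defined, with flux $\mathfrak f$, on a Runge domain $K\supset K_0$ whose complement consists of punctured discs. On each of them take a coordinate $z=t+i\theta$ with $0\le t<\infty$. We repeat the construction of \eqref{new}, with three changes.

First, by Theorem \ref{classical}(ii) we take $\hat a$ and $\hat b\omega$ meromorphic on $\overline M$ and affine in $s$.

Second, we take $\hat c$ itself to be a Laurent polynomial in $e^z$. Adding a tiny term, we may assume that its degree is positive and that its leading coefficient is nonzero and independent of $s$. We choose $\delta$ and $T$ so small that $\hat c\neq0$ for $-\delta\le t\le2T$, and we put $L=K\cup\{t\le T\}$.

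Third, we solve the two $\bar\partial$-problems on $\overline M$, for functions and for $1$-forms, allowing poles of a fixed large order on $Q$. This is possible because the corresponding first cohomology groups vanish. The errors in \eqref{new} are then $O(e^{-\delta N/4}e^{\nu t})$ for $t\ge0$, with $\nu$ fixed.

For large $N$, the function $a_N$ has no zeros in $\{t\ge\delta\}$. So $a_N$ and $b_N$ have no common zeros in $M$. There is $T_1$, independent of $s$, such that $|a_Nb_N|\ge1$ for $t\ge T_1$. The form $a_Nb_N\omega$ is meromorphic, with poles of order at least two on $Q$. Hence the ends are complete in the flat metric and have quadratic area growth.

Fix such an $N$, and solve $\Delta w=F_N(w)$ on $K\cup\{t\le\tau\}$ with $u=0$ on the boundary. Lemma \ref{decay}(i) applies to immersed flat discs in $\{T_1<t<\tau\}$, and the difference of two solutions obeys the maximum principle. So, as $\tau\to\infty$, these solutions converge on compact sets, uniformly in $s$. The limit $w_N$ is a solution on $M$ and is continuous in $s$. By the same lemma, $u_N$ and $\nabla u_N$ decay exponentially in the flat distance along each end.

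For large $N$, every point of $\partial L$ is the centre of a large flat disc free of zeros of $a_Nb_N$. So $|u_N|\le1$ on $\partial L$, and Claims \ref{sup} and \ref{inside} apply. As before, Remark \ref{degree} gives a parameter with the periods of $X_0$. We obtain an immersion of $M$ that approximates $X_0$ on $K_0$ and has flux $\mathfrak f$.

On each end the induced metric is $\cosh^2u_N\,|dZ|^2$, which is complete. Its curvature form is
\[
-\Big(\frac{|\nabla u_N|^2}{\cosh^2u_N}+\sinh^2u_N\Big)\,dx\wedge dy ,
\]
which is integrable by the exponential decay.
\end{proof}

\end{document}
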